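\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\ind}{\mathbf 1}
\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\lab}[1]{\underline{\emph{#1}}:}
\DeclareMathOperator{\dr}{dr}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\title[Escape in three dimensions]{Eulerian walkers and Lorentz mirror trajectories\\ escape in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
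An Eulerian walker leaves each site along its outgoing edges in cyclic order, beginning with an independent uniformly chosen edge. Priezzhev, Dhar, Dhar and Krishnamurthy (1996) predicted that it is confined in the plane and diffusive in higher dimensions. We prove that it is transient and converges to Brownian motion in every dimension $d\geq3$, provided that the lattice is sufficiently spread out and the cyclic order is centrally symmetric. We also prove that the Lorentz mirror model on $\Z^d$, $d\geq3$, has infinite trajectories at every sufficiently small density, and that they converge to Brownian motion. Both results follow from a criterion, checked at a single scale, for walks with local memory.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $d\geq3$ and $L\geq1$, and let $V_L$ be the set of nonzero vectors of $\Z^d$ with coordinates in $[-L,L]$. Fix a cyclic permutation $\varsigma$ of $V_L$ with $\varsigma(-v)=-\varsigma(v)$; the clockwise order of the four planar directions has this symmetry. Give each site a rotor, chosen independently and uniformly from $V_L$. The \defn{Eulerian walker}, or rotor walk, $X_0=0,X_1,\ldots$ applies $\varsigma$ to the rotor at its current site and then steps by the new value of that rotor.

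Priezzhev, Dhar, Dhar and Krishnamurthy \cite{PDDK} predicted that the nearest-neighbor walker fills a region of radius of order $n^{1/3}$ in the plane, and that it diffuses when $d\geq3$. The planar growth is now a theorem \cite{BP}. Bou-Rabee, Nguyen, Peres and Singh \cite{BNPS} proved that the same kind of confinement, with radius $n^{1/(d+1)}$, occurs in every dimension when the first step from each site is biased toward the origin. We prove that for large $L$ the Eulerian walker escapes confinement in every dimension $d\geq3$. The argument also proves the conjecture that the Lorentz mirror model has infinite trajectories in these dimensions.

\subsection{Eulerian walkers}

\begin{theorem}[Eulerian walkers]\label{thm:rotor}
Let $d\geq3$. There exists $L_0(d)<\infty$ such that the following hold for every $L\geq L_0$ and every $\varsigma$ as above.
\begin{enumerate}[label=\textup{(\roman*)}]
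\item \lab{Transience} almost surely, $|X_n|\to\infty$.
\item \lab{Invariance principle} the process $(n^{-1/2}X_{\lfloor nt\rfloor})_{t\geq0}$ converges in distribution to a centered Brownian motion with a nondegenerate covariance matrix.
\item \lab{Escape} the probability that the walker never returns to the origin tends to one as $L\to\infty$, uniformly in $\varsigma$.
\end{enumerate}
\end{theorem}

The prediction for the nearest-neighbor walker remains open.

\subsection{Lorentz mirrors}

At each site of $\Z^d$, independently with probability $p$, place a \defn{mirror}: a uniformly random perfect matching of the $2d$ incident edges. At the other sites, match each edge with the opposite one. A ray $X_0=0,X_1,\ldots$ enters the origin along a uniformly chosen edge, and it leaves every site along the edge matched to the one by which it came. Its trajectory is either a cycle or infinite. The ray is conjectured to escape with positive probability when $d\geq3$ and $p$ is small; see \cite{EGH}.

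\begin{theorem}[Lorentz mirrors]\label{thm:mirror}
Let $d\geq3$. There exists $p_0(d)>0$ such that the following hold for every $0<p\leq p_0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \lab{Infinite trajectories} the trajectory is infinite with positive probability, and this probability tends to one as $p\to0$.
\item \lab{Invariance principle} conditionally on the trajectory being infinite, $(n^{-1/2}X_{\lfloor nt\rfloor})_{t\geq0}$ converges in distribution to a positive multiple of standard Brownian motion.
\end{enumerate}
\end{theorem}

In both theorems, convergence in distribution is with respect to the randomness of the rotors or mirrors.

\subsection{Outline of the proofs}\label{sec:outline}

If the rotors or mirrors are revealed as they are met, both models become self-interacting walks. Theorem~\ref{thm:criterion} states that such a walk is transient once a certain hypothesis holds at one scale. We carry the hypothesis from a scale $r$ to a scale $R=\ell r$. While moving a distance $R$, the walker makes about $\ell^2$ moves of size $r$, which we call blocks. For $d=3$, about $\ell$ of them touch the set visited earlier. If each of these is deflected by $\lambda r$, the total deflection can be $\lambda R$, so counting intersections gives no improvement.
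\begin{enumerate}[label=\arabic*.,leftmargin=*]
\item \emph{Good states} (Sections~\ref{sec:setup} and~\ref{sec:regular}). From a good state a block has small drift. The blocks from two good states can be coupled so that they end at the same site and do not spread the difference between the two environments. States in a box remain good until the box has been visited many times, whatever happens far from it.
\item \emph{Local times and the potential} (Section~\ref{sec:potential}). The walk is uncontrolled in heavily visited boxes, and these could form a growing cluster. Dynkin's formula shows that the local time is almost harmonic off the cluster, so a long cluster forces many visits everywhere. Hence the cluster stays small.
\item \emph{Couplings} (Section~\ref{sec:coupling}). When the coupling of two blocks fails, its effect at scale $R$ is a smooth function of the resulting displacement. The first-order term is the drift, and the second-order term gains a factor $\ell^{-1}$.
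\item \emph{The drift} (Section~\ref{sec:drift}). The drift at scale $R$ is a weighted sum of a local, odd function of the environment. This sum is nearly a martingale in the time at which the environment was made, which gains a factor $\ell^{-1/8}$.
\item \emph{The first scale} (Section~\ref{sec:base}). For large $L$ or small $p$, a bounded number of blocks are unlikely to interact at all.
\end{enumerate}

\subsection{Related work}

Florescu, Levine and Peres \cite{FLP} proved that every simple rotor walk on $\Z^d$ visits at least $cn^{d/(d+1)}$ sites in $n$ steps. Transience was known for certain trees \cite{AH1}, for aligned initial rotors \cite{FGLP}, and for rotors given by the wired spanning forest \cite{Chan}. Other initial rotors give recurrence in every dimension \cite{AH2}. We know of no earlier transience theorem for independent uniform rotors on a Euclidean lattice.

The mirror model goes back to Ruijgrok and Cohen \cite{RC}, and Kozma and Sidoravicius \cite{KS} bounded the planar escape probability from below. The closest earlier result is due to Elboim, Gloria and Hern\'andez \cite{EGH}. For $d\geq4$ and small $p$, they proved diffusive behavior on every time scale polynomial in $1/p$. Lutsko and T\'oth \cite{LT} proved an invariance principle for the three-dimensional Lorentz gas in a limit of vanishing density.

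Elboim and Sly \cite{ES} found infinite cycles in the interchange process for $d\geq5$, and Elboim and Kozma \cite{EK} proved transience of weakly once-reinforced walk for $d\geq6$. Both inductions rely on the walk avoiding its past. We borrow their comparison with a walk in a fresh environment. From \cite{EK} we also take the adversary, which they call the demon, and its use to decouple distant boxes. Our scales, our graded classes of good states and the use of symmetry follow the analysis of random walk in isotropic random environments \cite{BK,SZ,BZ}. Comparing local times with a potential through Dynkin's formula and Freedman's inequality is the method of \cite[Section~3]{BNPS}. There it proves confinement, and here it excludes it.

\subsection{Notation and conventions}

\begin{itemize}[leftmargin=*]
\item $B(x,\rho)$ is a Euclidean ball. The norm $\|\cdot\|$ is the $\ell^1$ norm of a function or measure, and the largest absolute entry of a matrix. Lattice differences are written $\nabla$. We omit integer parts.
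\item Until the end of Section~\ref{sec:close}, $c$ and $C$ depend only on $d$, and $\ell$ is large.
\item With $\kappa=(\log\ell)^4$, both $f\lesssim g$ and $f=O^*(g)$ mean $|f|\leq C\kappa^Cg$. A quantity is \defn{negligible} if it is at most $\ell^Ce^{-c\kappa}$.
\item We use Freedman's inequality \cite{Freedman}, with a union bound over dyadic values of the bracket, in this form. A martingale with $M_0=0$ and increments at most $h$ satisfies $|M_n|\leq C(\sqrt{\kappa\langle M\rangle_n}+\kappa h)$ for all $n\leq\ell^C$, except with negligible probability.
\end{itemize}

\section{Walks with local memory}\label{sec:setup}

In this section we state the criterion from which Theorems~\ref{thm:rotor} and~\ref{thm:mirror} follow.

Fix a countable set of \defn{records}, one of which is \defn{blank}, and an involution of this set that fixes the blank record. An \defn{environment} $\omega$ assigns a record to every site. Its \defn{support}, the set of nonblank sites, is finite. A \defn{state} is a pair $(\omega,x)$, where $x$ is the position of the walker; it is blank if the support is empty. The \defn{symmetries} are generated by the translations and the reflection $x\mapsto-x$, which also applies the involution to each record.

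A \defn{walk with local memory} of range $a\geq1$ is a Markov chain on states, in which each step may be flagged as a \defn{tick}, with the following properties.
\begin{enumerate}[label=(W\arabic*)]
\item A step moves the walker by at most $a$. It changes only the records within distance $a$ of the walker, and its law depends only on them.
\item The transition law is invariant under the symmetries.
\item From every state, the walker almost surely leaves every finite set.
\end{enumerate}
A direction of motion can be stored in the record at the walker's site. The invariance principle needs one more property.
\begin{enumerate}[label=(W\arabic*),start=4]
\item The record at $x$ includes the number of steps taken from $x$. There is $C$ such that, from every state, the expected time to move a distance $\rho\geq2$ is at most $\rho^C$.
\end{enumerate}

\subsection{Scales and blocks}

Let $J\coloneqq6d(d+30)-2$, $j_*\coloneqq6d(d+25)-2$ and $\alpha\coloneqq1/(10J)$. Given $\ell_0$ and $r_0$, let $\ell_{k+1}\coloneqq\ell_k^{1+\alpha}$ and $r_{k+1}\coloneqq\ell_kr_k$. At level $k$ we write $\ell=\ell_k$, $r=r_k$ and
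\begin{gather*}
m\coloneqq\ell^2,\qquad\kappa\coloneqq(\log\ell)^4,\qquad N\coloneqq\kappa^2,\qquad r'\coloneqq r\kappa^{-d-3},\qquad\theta\coloneqq\ell^{-10d-300},\\
\lambda_j\coloneqq\ell^{-(j+2)/(6d)},\qquad\beta_j\coloneqq\exp\bigl\{-\bigl(\tfrac32-\tfrac j{2J}\bigr)(\log\ell)^2\bigr\}\qquad\text{for }0\leq j\leq J.
\end{gather*}
Thus $\lambda_J=\ell^{-d-30}$. Let $\eta\coloneqq\lambda_{j_*}=\ell^{-d-25}$, $\bar\lambda_j\coloneqq\max\{\lambda_j,\eta\}$ and $\delta_j\coloneqq\lambda_j+\ell^{-15}$. A plus sign refers to level $k+1$, and we write $R\coloneqq r_+$ and $R'\coloneqq r'_+$.

The ticks of the walk have level $0$. A tick of level $k$ at $x$ is \defn{crowded} if more than $3^dN$ ticks of level $k$, itself included, have occurred within distance $r$ of $x$. At each tick of level $k$ we toss an independent coin with success probability $1/m$. If the coin succeeds and the tick is not crowded, the tick also has level $k+1$. These coins do not influence the walker. A \defn{$k$-state} is a state whose records also store the number of ticks of each level below $k$ at each site. The $k$-states, with the ticks of level $k$, again form a Markov chain.

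A \defn{block} of level $k$ is the walk from a $k$-state, stopped at its first tick of level $k$ or when it is farther than $\kappa r$ from its start. In the second case it is \defn{cut}. It reads and changes only records within distance $2\kappa r$ of its start. Let $\dr(s)$ be the mean displacement of the block from $s$.

\subsection{The reference walk}

Let $\Sigma$ be a symmetric matrix with $\|r^{-2}\Sigma-I\|\leq1/(4d)$. Let $\Delta$ generate the continuous-time walk that jumps by each of $\pm(e_i+\sigma e_j)$, for $i<j$ and $\sigma=\pm1$, at rate $\tr\Sigma/(8d^2)+\sigma\Sigma_{ij}/4$, and by each of $\pm e_i$ at rate $\Sigma_{ii}/2-(d-1)\tr\Sigma/(4d^2)$. The rates have order $r^2$, and the covariance at time one is $\Sigma$. Let $\pi=\pi_\Sigma\coloneqq(1-\Delta)^{-1}\delta_0$ be the law of this walk at an exponential time of mean one. A \defn{$\pi$-walk} has independent steps with law $\pi$. Then
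\[
G\coloneqq\sum_{n\geq1}\pi^{*n}=(-\Delta)^{-1}\delta_0,\qquad G_m\coloneqq\sum_{n\geq1}(1-\tfrac1m)^{n-1}\pi^{*n}=m\pi_{m\Sigma}.
\]
The local limit theorem and the difference estimates for the heat kernel \cite[Chapters~2 and~4]{LL} give the following standard facts. The law $\pi$ has exponential tails on scale $r$ and is at least $cr^{-d}$ on $B(0,10r)$. For $i=0,1$, both $|\nabla^iG(x)|$ and $|\nabla^iG_m(x)|$ are at most $Cr^{-2}(1+|x|)^{2-d-i}$. Moreover,
\begin{equation}\label{eq:smooth}
\|\nabla^i\pi^{*n}\|\leq C(r\sqrt n)^{-i}\quad(i\leq3,\ n\geq2),\qquad\max\pi^{*n}\leq C(r\sqrt n)^{-d}\quad(n\geq d),
\end{equation}
and $\|\pi_\Sigma-\pi_{\Sigma'}\|\leq Cr^{-2}\|\Sigma-\Sigma'\|$. Except with negligible probability, a $\pi$-walk moves at most $\kappa r\sqrt n$ in $n$ steps, and it visits a given ball of radius $wr\geq r$ at most $C\kappa w^2$ times. We write $\phi$ for the uniform law on $\Z^d\cap B(0,r)$.

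\subsection{The criterion}

The \defn{boxes} of level $k$ are the cubes $r(z+[0,1)^d)$ with $z\in\Z^d$. For a box $b$, let $B_b$ be the ball of radius $\kappa^3r$ about its center. In the \defn{game for $b$}, the walk starts from any $k$-state that is blank on $B_b$, and it follows its rule while the walker is in $B_b$. While the walker is outside $B_b$, an adversary makes the steps. The adversary knows the past and may randomize. It may change the records at, and move the walker to, any sites within distance $a$ of the complement of $B_b$. The walk itself is an instance of this game.

\defn{Hypothesis $\mathrm H(k)$} asserts that there are sets $\cG^0\supset\cdots\supset\cG^J$ of $k$-states with the properties below. They contain the blank states, they are invariant under the symmetries, and membership depends only on the records within distance $3\kappa r$ of the walker.
\begin{enumerate}[label=(H\arabic*)]
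\item \lab{Drift} if $s\in\cG^j$, the block from $s$ is cut with probability at most $\theta$, and $|\dr(s)|\leq\lambda_jr$.
\item \lab{Coupling} let $s,s'\in\cG^j$ have the same position and environments that differ on the set $K$. Their blocks can be coupled so that, except with probability $\bar\lambda_j$, neither is cut, they end at the same site, and the final environments differ only within distance $r'$ of $K$.
\item \lab{Kernel} the displacement of the block from a blank state has law $\mu$ and covariance $\Sigma$, where $\|r^{-2}\Sigma-I\|\leq\sum_{i\leq k}\ell_i^{-1}$ and $\|\mu-\pi_\Sigma\|\leq\ell^{-d-20}$.
\item \lab{Persistence} let $E_b^j$ be the event that at some time the walker is in $b$, fewer than $N$ ticks of level $k$ have occurred in $b$, and the state is not in $\cG^j$. In the game for $b$, against every adversary, $\P(E_b^j)\leq\beta_j$.
\end{enumerate}

\begin{theorem}[Criterion]\label{thm:criterion}
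Let $d\geq3$. There exists $\ell_*(d)$ with the following property. Suppose that a walk with local memory of range $a$ satisfies $\mathrm H(0)$ for some $\ell_0\geq\ell_*$ and $r_0\geq\ell_0a$. Then $\mathrm H(k)$ holds for every $k$, and the walk from the blank state at the origin has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \lab{Transience} almost surely $|X_n|\to\infty$. The probability of visiting the origin after the $\ell_0$th tick of level $0$ is at most $C\ell_0^{-1/4}$.
\item \lab{Invariance principle} under \textup{(W4)}, $(n^{-1/2}X_{\lfloor nt\rfloor})_{t\geq0}$ converges in distribution to a nondegenerate centered Brownian motion, also conditionally on any event of positive probability.
\end{enumerate}
\end{theorem}

Until the end of Section~\ref{sec:close} we assume $\mathrm H(k)$ and prove $\mathrm H(k+1)$. States are $(k+1)$-states, and such a state belongs to $\cG^j$ if its underlying $k$-state does. Blocks, boxes and ticks have level $k$ unless stated otherwise. A block of level $k+1$ is called a \defn{long block}.

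\section{Regular sequences of blocks}\label{sec:regular}

We iterate (H2) and (H3), as outlined in step~1 of Section~\ref{sec:outline}. Let $s_0,s_1,\ldots$ be the states that separate successive blocks, with positions $x_0,x_1,\ldots$. The sequence is \defn{$j$-regular up to $n$} if
\begin{itemize}
\item none of the first $n$ blocks is cut or ends with a crowded tick;
\item $s_0,\ldots,s_n\in\cG^j$, and the positions of those outside $\cG^J$ have diameter at most $3\kappa^3r$.
\end{itemize}
A set of diameter $r$ contains at most $3^dN$ uncrowded ticks. Hence
\begin{equation}\label{eq:uncrowded}
\text{a ball of radius $wr\geq r$ contains at most $CNw^d$ uncrowded ticks.}
\end{equation}
In particular, only $O^*(1)$ states of a regular sequence lie outside $\cG^J$.

\begin{lemma}\label{lem:shadow}
Let $0\leq j\leq J$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The blocks can be coupled with a $\pi$-walk $S$ from $x_0$ so that, except with probability $O^*(\delta_j)$, the following holds for all $i<\ell^4$. If the sequence is $j$-regular up to $i$, then the next block is not cut and $x_{i+1}=S_{i+1}$.
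\item Let $s_0$ and $s_0'$ have the same position and differ on $K$. Couple their successive blocks by \textup{(H2)}, using identical blocks when the states agree within distance $3\kappa r$ of the walker. Except with probability $O^*(\delta_j)$, no coupling fails at an index $i<\ell^4$ up to which both sequences are $j$-regular. As long as both are regular and no coupling has failed, the environments differ only within distance $r$ of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply (H2) to a state in $\cG^j$ and a blank state, and then apply (H3). The block is uncut and matches an independent $\pi$-step, except with probability
\begin{equation}\label{eq:mismatch}
\lambda_j+2\ell^{-d-20}.
\end{equation}
Summing over $O^*(1)$ states outside $\cG^J$ and at most $\ell^4$ states in $\cG^J$ proves (i). The probability bound in (ii) follows in the same way.

A new site of disagreement lies within $2\kappa r$ of the start of the block that creates it, and within $r'$ of an older site of disagreement. Trace a site $y$ of disagreement back to $K$ in this way. If the chain had more than $r/r'=\kappa^{d+3}$ links, then $\kappa^{d+3}$ distinct blocks would start in $B(y,3\kappa r)$. This contradicts \eqref{eq:uncrowded}.
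\end{proof}

Toss the coin of probability $1/m$ at the end of every block, and let $\xi$ be the index of the first success. It is independent of the $s_i$, and $\xi\leq\kappa m$ except with negligible probability. If the sequence is regular up to $\xi$, the first tick of level $k+1$ occurs at index $\xi$. Let $\irr_j(s_0)$ be the probability that the sequence is not $j$-regular up to $\xi$. A final segment of a regular sequence is regular, so $\P(\xi>i)\,\E\irr_j(s_i)\leq\irr_j(s_0)$. Markov's inequality gives, up to a negligible error,
\begin{equation}\label{eq:markov}
\P\bigl(\irr_j(s_i)>t\text{ for some }i\leq\xi\bigr)\leq\ell^4\irr_j(s_0)/t.
\end{equation}
A state is \defn{$j$-tame} if $\irr_j(s)\leq\ell^{-15}$. A box is \defn{full} once $N/2$ ticks have occurred in it.

\begin{lemma}\label{lem:safe}
Let $n\leq\ell^4$. Suppose that the walker is at $x$, that it follows its rule in $B(x,3n\kappa r)$, and that no box meeting this ball is full. Suppose also that, with conditional probability at least $1-\theta$, the event $E_b^j$ occurs for none of these boxes, and those for which $E_b^J$ occurs lie in a set of diameter $3\kappa^3r$. Then the next $n$ blocks are $j$-regular, except with probability $O^*(\delta_j)$.
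\end{lemma}

\begin{proof}
By Lemma~\ref{lem:shadow}(i), the positions follow a $\pi$-walk up to and including the first irregular index. That walk adds at most $C\kappa<N/2$ ticks to each box. So no tick is crowded, and the definition of $E_b^j$ and $E_b^J$ excludes the other irregularities.
\end{proof}

By (H4) and a union bound, the lemma applies to a blank state with $j=J$ and $n=\ell^4$.

\section{Local times and the potential}\label{sec:potential}

We define the good states of level $k+1$ and show that they persist, apart from the bound on their drift. This is step~2 of Section~\ref{sec:outline}.

Let $\rho\coloneqq r\ell^{1/(2d)}$. For $s=(\omega,x)$, let $A(s)$ be the set of sites of $B(x,2\kappa_+R)$ within distance $\kappa^2r$ of the support of $\omega$. Consider the following conditions on $s$.
\begin{enumerate}
\item[(C0)] There is a ball $H$ of radius $2\rho$, the \defn{hole}, such that the following holds with probability at least $1-\theta^2$. The long block from $s$ is not cut, each state that it visits with position outside $H$ is in $\cG^J$, and none of its ticks outside $H$ is crowded.
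\item[(C$j$)] For $1\leq j\leq J$: condition (C0) holds; with probability at least $1-\theta^{1/2}$ the long block is an uncut $(j-1)$-regular sequence of blocks; and
\begin{equation}\label{eq:sparse}
|A(s)\cap B(y,wr)|\leq\kappa^{C_*}w^2r^d\qquad\text{for all $y$ and all }w\geq1.
\end{equation}
\end{enumerate}
The exponent $C_*(d)$ is fixed after \eqref{eq:trials-sparse}. We define $\cG^j_+$ as the set of states that satisfy (C$j$) and $|\dr_+(s)|\leq\lambda_j^+R$. These sets are nested, invariant and local, as $\mathrm H(k+1)$ requires. For $j\geq1$, condition (C$j$) gives $\irr_{j-1}(s)\leq\theta^{1/2}$. Summing $G$ over dyadic annuli, we see from \eqref{eq:sparse} that
\begin{equation}\label{eq:contacts}
\text{a $\pi$-walk visits $A(s)$ on average $O^*(\ell)$ times if $d=3$, and $O^*(1)$ times if $d\geq4$.}
\end{equation}
Similarly, in its first $n$ steps it visits $A(s)$ on average $O^*(\sqrt n)$ times.

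Consider the game for a box $Q$ of level $k+1$, with center $o$, against a fixed adversary. Let $U_i\coloneqq B(o,i\kappa_+R)$, and let $U$ be the union of the boxes contained in $B(o,\kappa_+^2R)$. Let $T$ be the time of the $N_+$th tick of level $k+1$ in $Q$.

\begin{proposition}\label{prop:persist}
For $0\leq j\leq J$ there is an event $\cE_j$ with $\P(\cE_j)\leq\ell^C(\beta_J^2+\beta_{j-1})$, where $\beta_{-1}\coloneqq0$, with the following property. Let $T_j$ be the first time at which the conditional probability of $\cE_j$ exceeds $\theta^3$. Every state with position in $Q$ that is reached before time $T\wedge T_j$ satisfies \textup{(C$j$)}.
\end{proposition}

Starting the game from a blank state in $Q$ shows that blank states satisfy (C$J$). Their drift vanishes by symmetry, so they belong to $\cG_+^J$.

\subsection{Dangerous boxes}

For a box $b\subset U$, the game for $Q$ is an instance of the game for $b$. Let $\mathsf v_b$ be the supremum, over adversaries in the game for $b$, of the conditional probability of $E_b^J$. It is a supermartingale that starts at most at $\beta_J$. It cannot increase in a step made from outside $B_b$, because the adversary could have made that step.

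Call $b$ \defn{dangerous} once $\mathsf v_b$ has exceeded $\theta^3$, and stop $\mathsf v_b$ at that time. If $B_b$ and $B_{b'}$ are disjoint, then in each step one of $\mathsf v_b,\mathsf v_{b'}$ cannot increase, so their product is a supermartingale. Thus both boxes become dangerous with probability at most $\theta^{-6}\beta_J^2$. Except with probability $\ell^C\beta_J^2$, therefore, all dangerous boxes lie in a set of diameter $3\kappa^3r$. We call their union the \defn{cluster}.

\subsection{Dynkin's formula}

A site of $U$ is \defn{wild} once the walker has been there in a state outside $\cG^0$ while its box was not full. Wild sites lie in dangerous boxes. A site is \defn{obstructed} if it is wild, lies in a full box, or lies outside $U$. Whenever no trial is running and the walker is at an unobstructed site, we start a \defn{trial}, which is a block from the current state. This state is in $\cG^0$, and it is in $\cG^J$ unless its box is dangerous.

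Let the $i$th trial start at $Y_i$ and end at $Y_i'$. When it ends, sample a site $\widehat Y_i$ by the coupling behind \eqref{eq:mismatch}. The increments $\widehat Y_i-Y_i$ are independent with law $\pi$. The trial is a \defn{mismatch} if it is cut or $\widehat Y_i\neq Y_i'$.

Let $\nu$ be the counting measure of $Y_1,\ldots,Y_I$. Define the smoothed local time $W$ and the smoothed Green function $g$ by
\[
W\coloneqq r^d\phi*\pi*\nu,\qquad g\coloneqq r^d\phi*G.
\]
Since $G*(\delta_0-\pi)=\pi$, we have $W=g*(\nu-\pi*\nu)$, and hence
\begin{equation}\label{eq:dynkin}
W=g*\sum_{i<I}(\delta_{Y_{i+1}}-\delta_{Y_i'})+\cN,\qquad\cN(y)\coloneqq\sum_{i\leq I}\bigl(g(\widehat Y_i-y)-\pi*g(Y_i-y)\bigr)+g*\chi(y),
\end{equation}
where $\chi\coloneqq\delta_{Y_1}-\delta_{Y_I'}+\sum_{i\leq I}(\delta_{Y_i'}-\delta_{\widehat Y_i})$. If $Y_{i+1}\neq Y_i'$, then both sites are within distance $a$ of an obstructed site. So $W-\cN$ is $\Delta$-harmonic at distance more than $2r$ from the sites obstructed when the $I$th trial starts.

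Choose a probability $\varphi$ supported in $B(o,R/8)$ such that $\sqrt\varphi$ has Lipschitz constant $CR^{-d/2-1}$. Let $Z$ be an auxiliary $\Delta$-walk with $Z_0\sim\varphi$, and let $\zeta$ be an independent exponential time of mean $(\kappa_+\ell)^2$. We write $\mathbf P$ and $\mathbf E$ for probability and expectation over $(Z,\zeta)$ alone.

Let $\cE_0$ be the event that the dangerous boxes do not lie in a set of diameter $3\kappa^3r$, or that one of the following fails for some $I$.
\begin{enumerate}[label=(\alph*)]
\item At most $CN$ trials start in each box.
\item There are at most $\kappa$ mismatches.
\item $\max_y|\cN(y)|\leq C\kappa^{3/2}$, which is $o(N)$.
\item $|\mathbf E\cN(Z_0)-\mathbf E\cN(Z_\zeta)|\lesssim(\ell^{2-d}\,\mathbf EW(Z_\zeta))^{1/2}+\ell^{2-d}$.
\item At most $2mN_+$ uncrowded ticks occur in $Q$ up to time $T$.
\end{enumerate}
We check that, apart from the first possibility, $\cE_0$ has negligible probability.

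Each trial ends with a tick in its own box with conditional probability at least $c$, and no trial starts in a full box. This gives (a). By (a) and \eqref{eq:mismatch}, the conditional probabilities of a mismatch sum to $O^*(\ell^{-20}+\lambda_0)\leq1$, which gives (b). The bound (e) is a binomial estimate.

For (c), note that $0\leq g\leq C$ and $|\nabla g(x)|\leq Cr^{-1}(1+|x|/r)^{1-d}$. By (a), the martingale in $\cN(y)$ has bracket at most $CN$. It is Lipschitz in $y$ with constant $\ell^C/r$, and it is $O(1)$ at distance $\ell^Cr$ from $U$. So Freedman's inequality on a net of $\ell^C$ points, together with (b), gives (c).

For (d), let $\psi$ be the law of $Z_\zeta$ and let $F\coloneqq g*(\varphi-\psi)=(\kappa_+\ell)^2r^d\phi*\psi$. Then $0\leq F\lesssim\ell^{2-d}$, and the left side of (d) is the absolute value of
\[
\sum_i\bigl(F(\widehat Y_i)-\pi*F(Y_i)\bigr)+\sum_y\chi(y)F(y).
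\]
The bound $|\varphi(y)-\varphi(y')|^2\leq CR^{-d-2}|y-y'|^2(\varphi(y)+\varphi(y'))$ is preserved by convolution with a probability. Hence $|F(y)-F(y')|^2\lesssim\ell^{-d}r^{-2}|y-y'|^2(F(y)+F(y'))$. Up to a negligible term, the bracket of the first sum is therefore $\lesssim\ell^{-d}\sum_i\pi*F(Y_i)\lesssim\ell^{2-d}\,\mathbf EW(Z_\zeta)$. Freedman's inequality and (b) give (d).

\subsection{Full boxes stay near the wild sites}

\begin{lemma}\label{lem:creep}
Off $\cE_0$, the following hold up to and including time $T$. Whenever a box meeting $U_7$ becomes full, there is a wild site within distance $\rho$ of it. Also, $O^*(\ell^2)$ trials start in $U_8$.
\end{lemma}

\begin{proof}
Let $\tau_1$ be the first time at which a box meeting $U_7$ becomes full with no wild site within distance $\rho$. Take a time no later than $T\wedge\tau_1$ by which all trials started earlier have ended, and form $W$ from those trials.

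We first record three properties of $W$. By (a), $W\leq CN$. In a full box without wild sites, every tick before the one that filled it started a trial. So $W\geq2c_1N$ within distance $3r$ of such a box, for some $c_1(d)>0$. Finally, at time one the $\Delta$-walk has density at least $cr^{-d}$ on $B(0,10r)$, so $\pi$ dominates a constant times its own average over that ball. Hence $W(y')\geq c_2W(y)$ whenever $|y-y'|\leq r$, for some $0<c_2(d)\leq1$.

Let $\tau$ be the first time at which $Z$ satisfies $W(Z)\geq c_1c_2N$ or is within distance $2r$ of the cluster or of $U^c$. Let $h\coloneqq\mathbf P(\tau<\zeta)$. Before $\tau$, the walk $Z$ is farther than $2r$ from every obstructed site. Optional stopping for $W-\cN$ gives
\[
\mathbf EW(Z_0)=\mathbf EW(Z_{\tau\wedge\zeta})+\mathbf E[\cN(Z_0)-\cN(Z_\zeta)]+\mathbf E[\cN(Z_\zeta)-\cN(Z_\tau);\tau<\zeta].
\]
By (c), the last term is $o(Nh)$. The walk $Z$ comes near the cluster or $U^c$ before time $\zeta$ with probability $O^*(\ell^{2-d})$. So $\mathbf EW(Z_{\tau\wedge\zeta})$ is at least $c_1c_2Nh-O^*(\ell^{2-d})$. It is also at least $\mathbf EW(Z_\zeta)-CNh$. A convex combination of these two bounds, with (d) and Young's inequality, gives
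\begin{equation}\label{eq:harnack}
Nh+\mathbf EW(Z_\zeta)\leq C\,\mathbf EW(Z_0)+O^*(\ell^{2-d}).
\end{equation}
Up to a negligible term, $\mathbf EW(Z_0)\leq C\ell^{-d}\nu(B(o,R/4))$. A trial from $B(o,R/4)$ that is not a mismatch ends with a tick in $Q$. This tick is uncrowded unless a box within distance $r$ was already full, and such a box is within distance $\rho$ of the cluster. By (a), (b) and (e), $\nu(B(o,R/4))\lesssim(\rho/r)^d+\ell^2\lesssim\ell^2$. Since $\phi*\pi*\psi\gtrsim R^{-d}$ on $U_8$, inequality \eqref{eq:harnack} yields
\begin{equation}\label{eq:h}
h\lesssim\ell^{2-d}\qquad\text{and}\qquad\nu(U_8)\lesssim\ell^2.
\end{equation}

It remains to exclude $\tau_1\leq T$ with $\tau_1$ finite. In that case form $W$ at time $\tau_1$. Let $\cC$ be the component of $\{W\geq c_1N\}$, for the jumps of $\Delta$, that contains the box just filled.

Suppose that $\cC$ has diameter less than $\rho/2$. Then it is far from the wild sites and from $U^c$, and it contains every full box within distance $2r$ of it. Form $W'\leq W$ and $\cN'$ at the first time at which a box in $\cC$ became full. Then $W'-\cN'$ is harmonic on $\cC$, and $W'<c_1N$ on the outer boundary of $\cC$. But $W'\geq2c_1N$ on that box. By (c), this contradicts the maximum principle.

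So $\cC$ has diameter at least $\rho/2$. Choose $n\asymp\rho/r$ points of $\cC\cap U_8$ whose values in some coordinate differ by at least $2r$. On the balls of radius $r$ about them, $W\geq c_1c_2N$. Before time $\zeta$, the walk $Z$ spends expected time $\gtrsim n\ell^{2-d}$ in these balls. From any starting point it spends expected time at most $C\log n$ there. Hence $h\gtrsim\ell^{1/(2d)}\ell^{2-d}$, contradicting \eqref{eq:h}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:persist}]
Let $s$ be a state with position $x\in Q$, reached before $T\wedge T_0$. Let $H$ be the ball of radius $2\rho$ about a point of a box that is dangerous at this time, or about $x$ if there is none. Except with conditional probability $\ell^{d+1}\theta^3$, the event $\cE_0$ does not occur, and $E_b^J$ occurs only for boxes that are already dangerous. By Lemma~\ref{lem:creep}, all full boxes meeting $U_7$ then stay deep inside $H$ up to time $T$. The long block from $s$ ends by time $T$. So outside $H$ its states are in $\cG^J$ and its ticks are uncrowded. Call such a long block tidy.

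A long block that is cut reaches distance $5iR$ from $x$ for each $i\leq\kappa_+/5$. For all but two values of $i$, it is farther than $2R$ from $H$ when it first does so. From such a time, with probability at least $c$, a $\pi$-walk stays within distance $R$ for $m$ steps, one of $m$ coins succeeds, and no block from a state in $\cG^J$ is mismatched. A tidy long block then ends before moving $2R$. So the probability of being tidy and cut is negligible. This proves (C0).

For $j\geq1$, let $\cE_j$ be the union of $\cE_0$, the events $E_b^{j-1}$ with $b\subset U$, and a negligible event. Off the latter, every segment of the walk with increments $\widehat Y_i-Y_i$ moves less than $\kappa_+R/2$ in $\ell^2$ steps and visits each ball of radius $wr\geq r$ at most $C\kappa w^2$ times. Off $\cE_j$ there are no wild sites. So, by Lemma~\ref{lem:creep},
\begin{equation}\label{eq:nofull}
\text{no box meeting $U_7$ is full up to time $T$.}
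\end{equation}
Inside $U_6$ the trials therefore follow one another without gaps. Divide those starting in $U_6$ into maximal runs along which $Y_{i+1}=\widehat Y_i$. A run begins with the first trial, after a mismatch, or near the boundary of $U_6$. In the last case it has at least $\ell^2$ trials if it meets $U_5$. By (b) and Lemma~\ref{lem:creep}, only $O^*(1)$ runs meet $U_5$. Thus, up to time $T$,
\begin{equation}\label{eq:trials-sparse}
\nu(U_5\cap B(y,wr))\lesssim w^2\qquad\text{for all $y$ and all }w\geq1.
\end{equation}
Every nonblank site of $U_4$ is within distance $2\kappa r$ of the start of a trial, so \eqref{eq:sparse} holds for a suitable $C_*$.

Statements \eqref{eq:nofull} and \eqref{eq:trials-sparse} concern the past and hold off $\cE_j$, so they hold at all times before $T\wedge T_j$. Off $\cE_j$, a long block started in $Q$ before $T$ is $(j-1)$-regular unless it or one of its blocks is cut. By (C0) and (H1), this has probability at most $\ell^3\theta$. Condition (C$j$) follows.
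\end{proof}

\section{Couplings at the next scale}\label{sec:coupling}

We prove (H2) at level $k+1$, as outlined in step~3 of Section~\ref{sec:outline}.

\begin{proposition}\label{prop:coupling}
Let $s$ and $s'$ satisfy \textup{(C$j$)}, have the same position, and differ on $K$. Their long blocks can be coupled as in \textup{(H2)}, with $R'$ in place of $r'$. The failure probability is $O^*(\ell^{-1/(2d)})$ if $j=0$, and $O^*(\bar\lambda_{j-1}\ell^{-1/(3d)})$ if $j\geq1$.
\end{proposition}

\begin{proof}[Proof for $j=0$]
Run the two walks identically until they come within distance $R'/2$ of $K$. If the long blocks end earlier, we are done. Otherwise let $R''\coloneqq r\ell^{1/d}$ and continue in three stages.

First run each walk until it is at distance at least $R''$ from the center of its own hole. This happens by (W3), after a move of at most $3R''$. By \eqref{eq:uncrowded} there are $O^*(\ell)$ uncrowded ticks in this stage, so a long block ends during it with probability $O^*(1/\ell)$. From its end, a $\pi$-walk hits the hole with probability $O(\rho/R'')=O(\ell^{-1/(2d)})$. By (C0) and Lemma~\ref{lem:shadow}(i), the rest of each long block is $J$-regular and follows a $\pi$-walk, except with probability $O^*(\ell^{-1/(2d)})$.

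Next run $\ell$ blocks of each walk. A long block ends during them with probability $O(1/\ell)$. By \eqref{eq:smooth}, the endpoints of the two $\pi$-walks have laws at distance $O(R''/(r\sqrt\ell))=O(\ell^{-1/(2d)})$. Couple this stage so that the two positions agree with the largest possible probability. In the first two stages the walkers move $O^*(r\sqrt\ell)=o(R')$, so the environments now differ only within distance $3R'/4$ of $K$.

Finally use Lemma~\ref{lem:shadow}(ii), with the same coins for both walks.
\end{proof}

Now let $j\geq1$ and write $\delta\coloneqq\delta_{j-1}$. The \defn{output} of a walk consists of its position and of its environment at distance more than $R'$ from $K$, both taken at its next tick of level $k+1$. Fix a function $\Psi$ of the output with values in $[0,1]$. Let $V(\sigma)$ be its expectation for the walk from the state $\sigma$, with $\Psi=0$ if there is no such tick.

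\begin{lemma}\label{lem:smooth}
Fix an environment $\omega^*$, and let $\mathcal S$ be the set of states that agree with it at distance more than $R'/2$ from $K$. There is a function $f$ on $\Z^d$ with $|\nabla f|\lesssim R^{-1}$ and $|\nabla^2f|\lesssim R^{-2}$ such that
\[
|V(\sigma)-f(z)|\lesssim\delta+\ell^{-2}
\]
for every $\sigma\in\mathcal S$ with $\irr_{j-1}(\sigma)\leq\ell^{-40}$ whose position $z$ is within distance $R'/4$ of $K$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:shadow}(ii), two $(j-1)$-tame states in $\mathcal S$ with the same position can be coupled to have the same output, except with probability $O^*(\delta)$. Let $\Psi_1(z)$ be the value of $V$ at one such state with position $z$, or zero if there is none. Let $\Psi_0(z)$ be the value of $\Psi$ at the output given by $z$ and $\omega^*$.

Let $n_1\coloneqq m\kappa^{-2d-10}$. Except with probability $O^*(\delta)$, the first $n_1\wedge\xi$ blocks from $\sigma$ are regular, follow a $\pi$-walk and move at most $R'/8$, so their states stay in $\mathcal S$. By \eqref{eq:markov} these states are also tame. Hence $V(\sigma)$ is within $O^*(\delta)+1/m$ of $f(z)$, where
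\[
f\coloneqq\frac1m\sum_{n=2}^{n_1}\Bigl(1-\frac1m\Bigr)^{n-1}\pi^{*n}*\Psi_0+\Bigl(1-\frac1m\Bigr)^{n_1}\pi^{*n_1}*\Psi_1.
\]
The bounds on $\nabla f$ and $\nabla^2f$ follow from \eqref{eq:smooth}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coupling} for $j\geq1$]
Long blocks from $s$ and $s'$ are cut with probability at most $\theta^2$. So, by maximal coupling of the outputs, it suffices to bound $V(s)-V(s')$ uniformly in $\Psi$.

Couple the two sequences of blocks as in Lemma~\ref{lem:shadow}(ii), with the same coins. Call $i$ active if $i<\xi$, both sequences are $(j-1)$-regular up to $i$, and no coupling has failed so far. Let $F_i$ be the event that $i$ is active and the next coupling fails. If no $F_i$ occurs and both sequences are regular up to $\xi$, the outputs agree. The Markov property gives
\begin{equation}\label{eq:first-failure}
V(s)-V(s')=\sum_i\E\bigl[\ind_{F_i}\bigl(V(s_{i+1})-V(s'_{i+1})+O(1/m)\bigr)\bigr]+O(\theta^{1/2}),
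\end{equation}
where $O(1/m)$ accounts for the coin tossed right after the failure. By \eqref{eq:markov}, we may assume that $\irr_{j-1}\leq\ell^{-40}$ at $s_{i+1}$ and $s'_{i+1}$, at a total cost $O(\ell^{44}\theta^{1/2})$.

If $x_i$ is farther than $4\kappa r$ from $K$, the two blocks are identical and fail with probability at most $\theta$. Otherwise call $i$ a contact, and apply Lemma~\ref{lem:smooth} with $\omega^*$ the environment of $s_i$. Taylor's formula gives
\[
f(x_{i+1})-f(x'_{i+1})=\nabla f(x_i)\cdot(x_{i+1}-x'_{i+1})+O^*(\ell^{-2}).
\]
The two endpoints agree when the coupling succeeds. So, given the past at an active index $i$, the mean of $\ind_{F_i}(x_{i+1}-x'_{i+1})$ is exactly $\dr(s_i)-\dr(s_i')$. By (H1) and (H2), an active contact with $s_i,s_i'\in\cG^h$ therefore contributes to \eqref{eq:first-failure} at most
\[
O^*\bigl(\lambda_h\ell^{-1}+\bar\lambda_h(\ell^{-2}+\delta)\bigr).
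\]
There are $O^*(1)$ active indices at which we must take $h=j-1$. They contribute $O^*(\bar\lambda_{j-1}\ell^{-1/(3d)})$, because $\delta\leq2\lambda_0$. At the others we take $h=J$. The set $K$ lies in the union of the two supports, so by \eqref{eq:contacts} and Lemma~\ref{lem:shadow}(i) the expected number of active contacts is $O^*(\ell+\ell^2\delta)$. Since $\lambda_J\leq\eta/\ell$, these indices contribute
\[
O^*\bigl((\ell+\ell^2\delta)\,\eta\,(\ell^{-2}+\delta)\bigr)=O^*(\bar\lambda_{j-1}/\ell).\qedhere
\]
\end{proof}

\section{The drift at the next scale}\label{sec:drift}

We bound $\dr_+$, as outlined in step~4 of Section~\ref{sec:outline}.

\begin{proposition}\label{prop:drift}
In the game for $Q$, except with negligible probability, every state $s$ with position in $Q$ that is reached before $T\wedge T_j$ satisfies $|\dr_+(s)|\leq\lambda_j^+R$.
\end{proposition}

For $j=0$, coupling $s$ with a blank state by Proposition~\ref{prop:coupling} gives $|\dr_+(s)|\lesssim\ell^{-1/(2d)}R$, which suffices. Let $j\geq1$, and define
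\[
\gamma(s)\coloneqq\frac{\dr(s)}{\lambda_Jr}\ind_{\{s\in\cG^J\}},\qquad F(s)\coloneqq\E_s\sum_{i<\xi}\gamma(s_i).
\]
The function $\gamma$ is odd under the reflection, has range $3\kappa r$, and satisfies $|\gamma|\leq1$. Condition (C$j$) and (H1) give $\dr_+(s)=\lambda_JrF(s)+O^*(\lambda_{j-1}r)$. The error term is $o(\lambda_j^+R)$. If $j\leq j_*$, so is the main term, because $|F|\leq m$ and $m\lambda_J\leq\lambda_{j-1}$. For $j>j_*$ it suffices to prove
\begin{equation}\label{eq:goal}
|F(s)|\lesssim\ell^{7/8}.
\end{equation}
From now on $j>j_*$, and tame means $j_*$-tame.

Write $s=(\omega,x)$ and $F(s)=\sum_y\Gamma(s,y)$, where
\[
\Gamma(s,y)\coloneqq\E_s\sum_{i<\xi}\gamma(s_i)\phi(x_i-y).
\]
Let $s^0$ be the blank state at $x$, so that $F(s^0)=0$. Let $A$ be the set of sites of $B(x,\kappa_+R/2)$ within distance $5\kappa r$ of the support of $\omega$. Under the coupling of Lemma~\ref{lem:shadow}(ii), the terms with $y$ farther than $5\kappa r$ from the support are the same for $s$ and $s^0$. The $\pi$-walk is unlikely to leave $B(x,\kappa_+R/3)$ before step $\xi$. Hence
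\begin{equation}\label{eq:localize}
F(s)=\sum_{y\in A}\bigl(\Gamma(s,y)-\Gamma(s^0,y)\bigr)+O(1).
\end{equation}
If $d\geq4$, then \eqref{eq:contacts} gives $F(s)\lesssim1$. So assume that $d=3$, and let $n\coloneqq\ell^{1/2}$.

\subsection{The drift as a sum of local terms}

For a state $\sigma$, let $\psi(\sigma,y)\coloneqq\E_\sigma[\gamma(s_n)\phi(x_n-y)]$. If $\sigma$ is tame and has position $z$, Lemma~\ref{lem:shadow}(i) gives
\[
|\psi(\sigma,y)|\leq\pi^{*n}*\phi(z-y)+O^*(\ell^{-15}r^{-3}).
\]
Suppose that two tame states have the same position and agree on $B(y,5\kappa r)$. By Lemma~\ref{lem:shadow}(ii), their values of $\psi(\cdot,y)$ differ by $O^*(\ell^{-15}r^{-3})$.

Consider all tame states with position $z$ that agree with $\omega$ on $B(y,5\kappa r)$. Let $\bar\psi(\omega,z,y)$ be, in each coordinate, the midpoint of the supremum and the infimum of $\psi(\cdot,y)$ over these states, or zero if there are none. Define
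\[
q(\omega,y)\coloneqq\sum_{z:\,|z-y|\leq2\kappa r\sqrt n}\bar\psi(\omega,z,y).
\]
Then $|q|\leq C$, and $q(\omega,y)$ depends only on the records in $B(y,5\kappa r)$. It is invariant under translations and odd under the reflection. In particular, it vanishes if $\omega$ is blank on that ball.

Let $f$ be $G_m$ times a Lipschitz cutoff that equals one for $r\ell^{7/8}\leq|v|\leq\kappa_+R/2$ and vanishes for $|v|\leq r\ell^{7/8}/2$ and for $|v|\geq\kappa_+R$. We can arrange that $|f|\leq Cr^{-3}\ell^{-7/8}$ and $|\nabla f|\leq Cr^{-4}\ell^{-7/4}$. Let
\[
\Phi_x(\omega)\coloneqq\sum_yf(y-x)q(\omega,y).
\]

\begin{lemma}\label{lem:local}
If $s=(\omega,x)$ satisfies \textup{(C$j$)} with $j>j_*$, then $F(s)=\Phi_x(\omega)+O^*(\ell^{7/8})$.
\end{lemma}

\begin{proof}
By \eqref{eq:sparse} and Lemma~\ref{lem:shadow}(i), the sites with $|y-x|<r\ell^{7/8}$ contribute $O^*(\ell^{7/8})$ both to \eqref{eq:localize} and to $\Phi_x(\omega)$. The sites with $|y-x|\geq\kappa_+R/2$ contribute negligibly to $\Phi_x(\omega)$.

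Let $y\in A$ with $|y-x|\geq r\ell^{7/8}$. The first $n$ blocks cannot come near $y$, so
\[
\Gamma(s,y)=\sum_{i\geq0}(1-\tfrac1m)^{i+n}\,\E_s\psi(s_i,y).
\]
By \eqref{eq:markov} and Lemma~\ref{lem:shadow}(i), we may take the $s_i$ tame and their positions a $\pi$-walk, at a total cost $O^*(\ell^{-12}r^{-3})$. If no earlier position was within distance $7\kappa r$ of $y$, then $s_i$ agrees with $\omega$ on $B(y,5\kappa r)$. In that case we may replace $\psi(s_i,y)$ by $\bar\psi(\omega,x_i,y)$, at the same total cost.

The $\pi$-walk enters $B(y,7\kappa r)$ with probability $O^*(r/|y-x|)$. After it has done so, the expected sum of $\pi^{*n}*\phi(x_i-y)$ is $O(r^{-3}n^{-1/2})$, by \eqref{eq:smooth}. So making the replacement in these terms as well costs $O^*(r^{-2}|y-x|^{-1}n^{-1/2})$.

We are left with $(1-\frac1m)^{n+1}\sum_zG_m(z-x)\bar\psi(\omega,z,y)$, in which only $|z-y|\leq2\kappa r\sqrt n$ matters. The gradient bound for $G_m$ now gives
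\[
\Gamma(s,y)=G_m(y-x)\,q(\omega,y)+O^*\bigl(\ell^{-1/4}r^{-2}|y-x|^{-1}\bigr).
\]
The same holds for $s^0$, with $q=0$. By \eqref{eq:sparse}, the errors sum over $A$ to $O^*(\ell^{3/4})$.
\end{proof}

\subsection{Cancellation}

\begin{proof}[Proof of Proposition~\ref{prop:drift}]
By Lemma~\ref{lem:local}, it remains to show that $\Phi_x\lesssim\ell^{7/8}$ for all $x\in Q$ at all times before $T\wedge T_j$. Since $\Phi_x$ has Lipschitz constant $O^*(\ell^2/r)$ in $x$, it suffices to do this for a fixed $x$, except with negligible probability. Initially $\Phi_x=0$.

A \defn{piece} consists of $n$ consecutive blocks. It begins whenever a trial starts in $U_3$ before $T\wedge T_j$ and no piece is running. Until $T\wedge T_j$, the value of $\Phi_x$ changes only during pieces. By \eqref{eq:trials-sparse} there are $O^*(\ell^2/n)$ pieces. A piece changes $q(\cdot,y)$ at $O^*(nr^3)$ sites $y$, so it changes $\Phi_x$ by $O^*(n\ell^{-7/8})$.

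Let a piece start from $(\omega,z)$ and end with environment $\widetilde\omega$. Replacing $f(y-x)$ by $f(z-x)$ throughout its increment costs $O^*(n^2\ell^{-7/4})$. What remains is $f(z-x)$ times
\[
D\coloneqq\sum_y\bigl(q(\widetilde\omega,y)-q(\omega,y)\bigr).
\]
Couple the piece, by Lemma~\ref{lem:shadow}(ii), with a piece from the blank state at $z$, and let $D^0$ be the corresponding sum for the latter. By symmetry, $\E D^0=0$. By \eqref{eq:nofull}, the definition of $T_j$ and Lemma~\ref{lem:safe}, both pieces are $j_*$-regular and the coupling succeeds, except with probability $O^*(\ell^{-15})$.

On that event, the terms of $D$ and $D^0$ agree when $y$ is farther than $6\kappa r$ from the support of $\omega$. They vanish unless $y$ is within distance $7\kappa r$ of the start of a block of the piece. So $|D-D^0|$ is at most $O^*(r^3)$ times the number of these blocks that start within distance $13\kappa r$ of the support. By \eqref{eq:trials-sparse}, this number has conditional mean $O^*(\sqrt n)$.

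The conditional mean of the increment is thus $O^*(n^2\ell^{-7/4}+\sqrt n\,\ell^{-7/8})$. Summed over the pieces, this is $O^*(\ell^{3/4}+\ell^{7/8})$. By Freedman's inequality, the martingale part is $O^*(n\ell^{-7/8}(\ell^2/n)^{1/2})=O^*(\ell^{3/8})$, except with negligible probability. This proves \eqref{eq:goal}.
\end{proof}

\section{Proof of the criterion}

We close the induction and then derive the two conclusions of Theorem~\ref{thm:criterion}.

\subsection{The induction}\label{sec:close}

Property (H1) at level $k+1$ holds by the definition of $\cG_+^j$, because $\theta^2\leq\theta_+$. We have $\bar\lambda_{j-1}\leq\ell^{1/(6d)}\bar\lambda_j$ and $\bar\lambda_j^+\geq\ell^{-(d+30)\alpha}\bar\lambda_j$, where $(d+30)\alpha<1/(12d)$. So Proposition~\ref{prop:coupling} gives (H2).

By Propositions~\ref{prop:persist} and~\ref{prop:drift} and Doob's inequality, the event in (H4) has probability at most $\theta^{-3}\P(\cE_j)$ plus a negligible term. This is at most $\ell^C(\beta_J^2+\beta_{j-1})\leq\beta_j^+$, by the choice of $\alpha$.

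For (H3), let $\epsilon\coloneqq\ell^{-d-20}$. Blank states satisfy (C$J$). So, by (H2), the law $\mu_+$ is within $O(m\eta)$ of $\E\mu^{*\xi}$. Telescoping gives
\[
\|\mu^{*n}-\pi^{*n}-n(\mu-\pi)*\pi^{*(n-1)}\|\leq n^2\epsilon^2.
\]
The moments of $\mu-\pi$ of order at most two vanish, and its third absolute moment is $O^*(\epsilon r^3)$. By Taylor's formula and \eqref{eq:smooth}, $\|(\mu-\pi)*\pi^{*(n-1)}\|\lesssim\epsilon n^{-3/2}$. Averaging over $n=\xi$ gives
\[
\|\mu_+-\pi_{m\Sigma}\|\lesssim m\eta+m^2\epsilon^2+\epsilon/\ell\lesssim\epsilon/\ell.
\]
Hence $\|R^{-2}\Sigma_+-r^{-2}\Sigma\|\lesssim\epsilon/\ell$ and $\|\mu_+-\pi_{\Sigma_+}\|\lesssim\epsilon/\ell$, which proves (H3). This completes the induction. It also shows that $r_k^{-2}\Sigma_k$ converges to a nondegenerate matrix.

\subsection{Transience}

By Lemmas~\ref{lem:shadow} and~\ref{lem:safe}, for every $k$, except with probability $\ell^{-14}$,
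\begin{equation}\label{eq:long}
\text{the first $\ell^4$ blocks of level $k$ are $J$-regular and follow a $\pi$-walk.}
\end{equation}
That walk avoids $B(0,r\ell^{1/4})$ from its $\ell$th step on, except with probability $C\ell^{-1/4}$. In that case $|X_n|\geq r$ between the $\ell$th and the $\ell^4$th tick of level $k$. These ticks are uncrowded. So, except with negligible probability, the $\ell_+$th tick of level $k+1$ precedes the $\ell^4$th tick of level $k$, and the time intervals of consecutive levels overlap. Since $\sum_k\ell_k^{-1/4}\leq C\ell_0^{-1/4}$, the Borel--Cantelli lemma proves Theorem~\ref{thm:criterion}(i).

\subsection{The invariance principle}

Assume (W4). Constants may now depend on the walk, and $k\to\infty$. Note that $r_k$ is a constant times $\ell_k^{1/\alpha}$.

We first show that, except with probability $O(\ell^{-14})$, each of the first $\ell^4$ blocks of level $k$ has at most $r^2\ell^{1/100}$ steps. Let $i_0$ be the least level with $\log r_{i_0}\geq(\log r)^{2/3}$. Then $r_{i_0}=r^{o(1)}$ and $k-i_0=O(\log\log r)$. Consider the events $\cE_J$ of the boxes of levels $i_0+1,\ldots,k$ within distance $r^2$ of the origin. Each has probability at most $\exp\{-c(\log r)^{4/3}\}$, so we may assume that none occurs.

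While the blocks of level $k$ follow a $\pi$-walk, no box of that level becomes full, except with negligible probability. By \eqref{eq:nofull} and downward induction, the same holds at every level down to $i_0$. So no tick of these levels is crowded, and all states are in $\cG^0$ at level $i_0$. By (H1) and (W4), from each such state a tick of level $i_0$ occurs within $r_{i_0}^C$ steps with probability at least $1/2$. Hence, except with probability $1/r$, consecutive ticks of level $i_0$ are at most $r_{i_0}^C(\log r)^2$ steps apart. Likewise, consecutive ticks of level $i+1$ are at most $\ell_i^2(\log r)^2$ ticks of level $i$ apart. The product of these bounds is $r^{2+o(1)}$, as claimed.

Next let $n\coloneqq\ell^{1/2}$. Let $nt_k$ be the expected number of steps in the first $n$ blocks, with the length of each block truncated at $r^2\ell^{1/100}$. The number of ticks of level $0$ in an uncut block is at least a geometric variable of mean $(r/r_0)^2$, so $t_k\geq cr^2$.

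Divide the walk into pieces of $n$ blocks. Couple each piece, by Lemma~\ref{lem:shadow}(ii), with an independent piece from a blank state. The records count steps, so the two pieces take the same number of steps from each site farther than $r$ from the earlier support. The remaining steps belong to blocks that start within distance $O^*(r)$ of a block of an earlier piece. For the $\pi$-walk, a piece has on average $O^*(\sqrt n)$ such blocks. The inequalities of Markov and Chebyshev now give, for each $\ell^{9/10}\leq v\leq\ell^4$,
\begin{equation}\label{eq:time}
\text{the first $v$ blocks have }vt_k\bigl(1+O(\ell^{-1/20})\bigr)\text{ steps, with probability }1-O(\ell^{-1/20}).
\end{equation}
With high probability, the first $\ell_+$ blocks of level $k+1$ consist of $\ell_+m(1+O(\ell^{-1/4}))$ blocks of level $k$. Comparing \eqref{eq:time} at the two levels gives $t_{k+1}=mt_k(1+O(\ell^{-1/20}))$. So $t_k/r_k^2$ has a positive finite limit.

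For a large number $M$ of steps, choose $k$ with $t_k\ell_k\leq M<t_{k+1}\ell_{k+1}$. Each block has diameter $o(\sqrt M)$. So \eqref{eq:long}, \eqref{eq:time} and Donsker's theorem for the $\pi$-walk give convergence to Brownian motion with covariance $\lim\Sigma_k/t_k$. Any event can be approximated by events determined by the first block of level $k$, and the later steps of the $\pi$-walk are independent of that block. This gives the conditional statement and completes the proof of Theorem~\ref{thm:criterion}.\qed

\section{The first scale}\label{sec:base}

We verify $\mathrm H(0)$ for both models, as outlined in step~5 of Section~\ref{sec:outline}. Fix $\ell_0\geq\ell_*$, and let $\kappa$, $N$, $r$ and $r'$ refer to level $0$. We choose a large constant $\Lambda$ and then a large constant $M$, and finally let the range $a$ tend to infinity. The notation $o(1)$ refers to this last limit.

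\subsection{The two walks}

For the Eulerian walker let $a\coloneqq\sqrt d\,L$. A record is blank until the first departure from its site. After that it holds the rotor and the number of departures. Each step is a tick, independently, with probability $\Lambda^{-2}$. The symmetry of $\varsigma$ gives (W2). Each full turn of a rotor adds $\sum_{v\in V_L}|v|^2$ to $|X|^2$, and in a ball of radius $\rho$ the incomplete turns contribute $O(\rho^{d+1})$. This gives (W3) and (W4). The \defn{free walk} has independent uniform steps in $V_L$.

For the mirror model let $a\coloneqq\sqrt d\lceil1/p\rceil$. A record holds the matching at its site once it has been revealed, the incident edges already used, and the number of steps taken from the site. At the walker's site it also holds the direction of motion, which is chosen uniformly if absent. We modify the dynamics so that the ray cannot be trapped. If it is about to cross a used edge, it becomes a \defn{ghost}. A ghost jumps by a uniform vector of $V_{\lceil1/p\rceil}$. After each jump, with probability $1/2$, it takes a uniform direction and becomes a ray again. Each step is a tick, independently, with probability $p\Lambda^{-2}$.

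This walk agrees with the true ray until the trajectory closes, which can happen only at the origin. Each edge is crossed at most once and the jumps of a ghost are centered, so the same computation with $|X|^2$ gives (W3) and (W4). The \defn{free walk} draws a new matching at every step and never becomes a ghost. Its straight stretches between mirrors are called flights.

In both models choose $r\asymp\Lambda a$ so that the displacement of the free walk at its first tick has covariance asymptotic to $r^2I$, as $a\to\infty$ and then $\Lambda\to\infty$.

\begin{lemma}\label{lem:free}
For every $\epsilon>0$ there is $C(\epsilon)$ with the following property, for every $D\geq1$ and all large $a$. Two free walks started within distance $Da$ of each other can be coupled so that, except with probability $\epsilon$, they coalesce, possibly at different times. They do so within distance $C(\epsilon)Da$ and within $C(\epsilon)D^2$ steps for the Eulerian walker, or as many flights for the ray.
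\end{lemma}

\begin{proof}
For the Eulerian walker, the coordinates after $n$ steps are, up to $o(1)$ in total variation, independent sums of uniform variables. For the ray, first couple the directions of the flights so that they agree after a bounded number of flights. Given the directions, the coordinates after $n$ further flights are independent sums of signed geometric variables. In both cases the coordinates are log-concave and, with high probability, have variance at least $cna^2$. A shift by $O(Da)$ therefore changes their law by $O(D/\sqrt n)$. Take $n$ to be a large multiple of $D^2$ and use a maximal coupling.
\end{proof}

By the lemma, averaging over a ball of radius $\epsilon'r$ changes the law of the free displacement at the first tick by little in total variation, if $\epsilon'$ is small. The same is true of $\pi_{r^2I}$. By the central limit theorem, the two averaged laws have the same limit. So the distance between the two laws themselves tends to zero as $a\to\infty$ and then $\Lambda\to\infty$.

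\subsection{Sparse states}

A state $(\omega,x)$ of the Eulerian walker is \defn{sparse} if $x$ is blank and $B(x,2\kappa r)$ has at most $M$ nonblank sites. A state of the ray is sparse if $B(x,2\kappa r)$ has at most $M$ known mirrors, and its nonblank sites lie on at most $M$ lattice segments all of whose edges are used. A single site counts as a segment. We take every $\cG^j$ to be the set of sparse states.

The Eulerian walker is \defn{released} at time zero. The ray is released when it first turns at a newly found mirror or ceases to be a ghost.

\begin{lemma}\label{lem:release}
From a sparse state, the release occurs within distance $CDa$ and before the first tick, except with probability $Ce^{-cD}+CD\Lambda^{-2}+o(1)$. From the release to the end of the block, the walk can be coupled with the free walk, except with probability $o(1)$.
\end{lemma}

\begin{proof}
The Eulerian walker follows the free walk until it meets a nonblank site. The number of steps in a block is bounded in probability, and each step meets such a site with probability $o(1)$.

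Before its release, the ray crosses only unused edges, so each known mirror deflects it at most $2d$ times. Each straight stretch meets a bounded number of nonblank sites. Each other site turns the ray with probability at least $p/2$. A ghost makes a geometric number of jumps. This gives the first claim.

Call a line clean if, within the ball, it contains no used edge and no known mirror away from the walker's site. On each straight stretch, only a bounded number of sites are nonblank or lie on a perpendicular line that is not clean. A mirror is drawn at one of them with probability $O(p)$. A ghost lands on an unclean line with probability $o(1)$. The number of stretches in a block is bounded in probability. So, except with probability $o(1)$, the ray travels only on clean lines after its release, and the free walk draws no mirror at a nonblank site. The two walks then agree.
\end{proof}

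Let two sparse states have the same position $x$ and differ on $K$. If $K$ is farther than $r'/2$ from $x$, run them identically until the release and then couple both with the same free walk. Otherwise run each until its release, and make the two free walks coalesce by Lemma~\ref{lem:free}. For large $\Lambda$, this happens within distance $r'/4$ of $x$ and before the first tick. In either case the final environments differ only within distance $r'$ of $K$.

The free block is cut with probability at most $Ce^{-c\kappa}$, and all other errors can be made as small as we wish by taking $D$, $\Lambda$ and $a$ large. This proves (H2) and, with the remark after Lemma~\ref{lem:free}, also (H3). Coupling with a blank state, whose drift is zero, gives (H1). The choice of $\Lambda$ does not depend on $M$.

\subsection{Persistence}

Consider the game for a box $b$, up to the $N$th tick in $b$. Let $U$ be the concentric cube of side $\kappa^2r$. There are $c_0>0$ and $n_0$, depending on $\ell_0$ and $\Lambda$ but not on $M$ or $a$, such that the free walk from any site of $U$ stays in $U$ and ticks in $b$ within $n_0$ steps, or flights, with probability at least $2c_0$. For the ray we assume here that its first direction points toward the more distant of the two corresponding faces.

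\begin{proof}[Proof of \textup{(H4)} for the Eulerian walker]
While at most $M$ sites of $U$ have been visited, each first visit to a site of $U$ is followed within $n_0$ steps by a tick in $b$, with conditional probability at least $c_0$. So for large $M$, except with probability $\beta_0/2$, at most $M$ sites of $U$ are visited before the $N$th tick in $b$.

On this event no rotor in $U$ completes a turn, since each site of $U$ has more than $M$ neighbors in $U$. So no directed edge from a site of $U$ is used twice. Call a site deep if it is farther than $a$ from $U^c$. A deep site is entered only from $U$, hence at most $M$ times. Its exits therefore lead to the targets of its first $M+1$ rotor positions, and these targets are distinct.

When a deep site is first left, its rotor is uniform. Except with probability $o(1)$, none of its first $M+1$ targets is a site already visited, or is among the first $M+1$ targets of an earlier deep site. Then no site farther than $2a$ from $U^c$ is visited twice. So every state with position in $b$ is sparse.
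\end{proof}

\begin{proof}[Proof of \textup{(H4)} for the ray]
A \defn{renewal} is the discovery of a mirror in $U$, or a jump of a ghost from within distance $a$ of $U$. A \defn{run} is a maximal straight stretch in $U$ with no mirror in its interior, or a single site of $U$ visited by a ghost. Stop when there have been more than $M$ runs.

As in Lemma~\ref{lem:release}, except with probability $o(1)$, the perpendicular lines through each mirror found in $U$ are clean in $U$ when it is found. With probability at least $c$, such a mirror sends the ray along one of them toward the more distant face. With probability at least $c$, a ghost within distance $a$ of $U$ makes a bounded number of further jumps and resumes inside $U$, on a clean line and in such a direction. So each renewal is followed by a tick in $b$, within a bounded number of further renewals, with conditional probability at least $cc_0$. Thus there is $M_1$, not depending on $M$, such that at most $M_1$ renewals occur, except with probability $\beta_0/4$.

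Every run starts or ends at a mirror, at a jump of a ghost or at the initial site, or else it crosses $U$. Each mirror touches at most $2d$ runs. A crossing reveals at least $1/p$ new sites. So for large $M_1$, except with probability $\beta_0/4$, there are at most $2M_1$ crossings before $M_1+1$ mirrors have been found. With $M\coloneqq(2d+6)M_1$, the stopping never takes place, and every state with position in $b$ is sparse.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:rotor} and~\ref{thm:mirror}]
For each $\ell_0\geq\ell_*$, we have shown that $\mathrm H(0)$ holds for all large $L$, uniformly in $\varsigma$, and for all small $p$. Theorem~\ref{thm:criterion} gives parts (i) and (ii) of Theorem~\ref{thm:rotor}.

By the coupling with the free walk, the probability of a return to the origin before the $\ell_0$th tick is $o(1)$. The probability of a later return is at most $C\ell_0^{-1/4}$. Since $\ell_0$ is arbitrary, this proves Theorem~\ref{thm:rotor}(iii) and Theorem~\ref{thm:mirror}(i).

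The true trajectory is infinite exactly when the modified ray never becomes a ghost, and then the two coincide. Conditioning on this event in Theorem~\ref{thm:criterion}(ii) proves Theorem~\ref{thm:mirror}(ii). The limiting covariance is a multiple of the identity because the mirror model is invariant under permutations and sign changes of the coordinates.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AH1} O. Angel and A. E. Holroyd, Rotor walks on general trees, \emph{SIAM J. Discrete Math.} 25 (2011).
\bibitem{AH2} O. Angel and A. E. Holroyd, Recurrent rotor-router configurations, \emph{J. Comb.} 3 (2012).
\bibitem{BZ} E. Bolthausen and O. Zeitouni, Multiscale analysis of exit distributions for random walks in random environments, \emph{Probab. Theory Related Fields} 138 (2007).
\bibitem{BNPS} A. Bou-Rabee, T.-M. Nguyen, Y. Peres and A. Singh, Limit shapes for centrally excited walks, arXiv:2610.10162.
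\bibitem{BP} A. Bou-Rabee and Y. Peres, preprint on the range of the planar rotor walk (2026), as cited in \cite[Section~1.5]{BNPS}.
\bibitem{BK} J. Bricmont and A. Kupiainen, Random walks in asymmetric random environments, \emph{Comm. Math. Phys.} 142 (1991).
\bibitem{Chan} S. H. Chan, Rotor walks on transient graphs and the wired spanning forest, \emph{SIAM J. Discrete Math.} 33 (2019).
\bibitem{EGH} D. Elboim, A. Gloria and F. Hern\'andez, Diffusivity of the Lorentz mirror model in high dimensions, preprint (2025).
\bibitem{EK} D. Elboim and G. Kozma, Once-reinforced random walk in high dimensions, arXiv:2601.17972.
\bibitem{ES} D. Elboim and A. Sly, Infinite cycles in the interchange process in five dimensions, preprint (2022).
\bibitem{FGLP} L. Florescu, S. Ganguly, L. Levine and Y. Peres, Escape rates for rotor walks in $\Z^d$, \emph{SIAM J. Discrete Math.} 28 (2014).
\bibitem{FLP} L. Florescu, L. Levine and Y. Peres, The range of a rotor walk, \emph{Amer. Math. Monthly} 123 (2016).
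\bibitem{Freedman} D. A. Freedman, On tail probabilities for martingales, \emph{Ann. Probab.} 3 (1975).
\bibitem{KS} G. Kozma and V. Sidoravicius, Lower bound for the escape probability in the Lorentz mirror model on $\Z^2$, \emph{Israel J. Math.} 209 (2015).
\bibitem{LL} G. F. Lawler and V. Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.
\bibitem{LT} C. Lutsko and B. T\'oth, Invariance principle for the random Lorentz gas: beyond the Boltzmann--Grad limit, \emph{Comm. Math. Phys.} 379 (2020).
\bibitem{PDDK} V. B. Priezzhev, D. Dhar, A. Dhar and S. Krishnamurthy, Eulerian walkers as a model of self-organized criticality, \emph{Phys. Rev. Lett.} 77 (1996).
\bibitem{RC} T. W. Ruijgrok and E. G. D. Cohen, Deterministic lattice gas models, \emph{Phys. Lett. A} 133 (1988).
\bibitem{SZ} A.-S. Sznitman and O. Zeitouni, An invariance principle for isotropic diffusions in random environment, \emph{Invent. Math.} 164 (2006).
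\end{thebibliography}
\end{document}
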